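\documentclass[10pt,journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsfonts,bm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\herm}{{\sf H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\A}{{\bf A}}
\newcommand{\Cm}{{\bf C}}
\newcommand{\G}{{\bf G}}
\newcommand{\Hm}{{\bf H}}
\newcommand{\I}{{\bf I}}
\newcommand{\J}{{\bf J}}
\newcommand{\M}{{\bf M}}
\newcommand{\U}{{\bf U}}
\newcommand{\W}{{\bf W}}
\newcommand{\X}{{\bf X}}
\newcommand{\Y}{{\bf Y}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Sg}{{\bm\Sigma}}
\newcommand{\Th}{{\bm\Theta}}
\newcommand{\Pj}{{\bm\Pi}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\begin{document}

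\title{Clusters of Zeros under Differentiation:\\ Kakeya's Problem up to a Constant Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The order of magnitude in Kakeya's 1917 problem on the zeros of derivatives is determined. If a polynomial of degree $n$ has $p$ zeros in the unit disc, then for every $k<p$ its $k$-th derivative is shown to have at least $p-k$ zeros in the disc of radius $12n/p$. No radius below $n/(\pi p)$ is valid, whatever $n$, $p$ and $k$. The result extends to clusters in convex sets, where it gives a quantitative Gauss--Lucas theorem that is uniform in the order of the derivative. The proof isolates the cluster by contour integration and expresses the resulting integrals through the spectrum of a random compression of a diagonal matrix. An explicit condition under which a complex integral over the unitary group cannot vanish is then established. Examples are given that prove the sharpness of the bounds.
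\end{abstract}

\section{Introduction}

A tight cluster of zeros is a basic obstacle to computing the roots of a polynomial. Fast root finders get around it by locating the cluster through the zeros of a high order derivative \cite{NEF96,PAN02}. They rely for this on a complex counterpart of Rolle's theorem. On the real line, a real polynomial with $p$ zeros in an interval has a $k$-th derivative with at least $p-k$ zeros in that interval. In the plane, the Gauss--Lucas theorem gives the same conclusion for a convex set, provided that the set contains \emph{all} the zeros. When it contains only $p$ of the $n$ zeros, the other $n-p$ can pull the zeros of the derivative out of it. The question is how far.

Kakeya \cite{KAK17} showed that there is a finite radius $\varphi(n,p)$ such that, whenever $p$ zeros lie in the unit disc, $p-1$ zeros of the derivative lie in the concentric disc of that radius. Finding the least such radius is known as Kakeya's problem; see \cite[Secs.~25--26]{MAR66} for its history. It is classical that $\varphi(n,2)=\csc(\pi/n)$. For general $p$, Marden \cite{MAR39} obtained the bound $\csc(\pi/(2(n-p+1)))$, and Biernacki the bound $\prod_{j=1}^{n-p}(n+j)/(n-j)$. For $p=n/2$, the first is linear in $n$ and the second is exponential, and iterating them to reach the $k$-th derivative costs a further factor at each step. For the single order $k=p-1$, Coppersmith and Neff \cite{COP94} obtained a radius of order $n^{1/3}$ when $p$ is proportional to $n$.

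Later work has treated the case where almost all zeros belong to the cluster. Richards conjectured that, for a bounded convex set and $\varepsilon>0$, the first derivative has $p-1$ zeros within $\varepsilon$ of the set once $p/n$ is close enough to one. This was proved up to a logarithm in \cite{RIC19}, and in full by Totik \cite{TOT22}, who also estimated the dependence on $\varepsilon$. In another direction, limiting zero distributions of high order derivatives have been studied for random or structured polynomials, e.g., in \cite{MFR24,HAL26,ORO26,JAL26,ZHU26}. Such limits disregard $o(n)$ zeros, and so do not give the exact count $p-k$. To the best of our knowledge, the order of magnitude of Kakeya's radius has remained unknown, already for the first derivative.

Our approach has points in common with the eigen-inference method of Couillet, Silverstein, Bai and Debbah \cite{COU11}, which builds on Mestre \cite{MES08}. There, one cluster of eigenvalues is singled out by a Cauchy integral along a contour that surrounds it. The zeros of the empirical Stieltjes transform attached to the cluster are counted exactly by means of a contour integral known to vanish. These zeros, which are critical points of the characteristic polynomial, are then identified with the eigenvalues of a diagonal matrix from which one direction has been projected out. The count in \cite{COU11} needs a gap between clusters, and no gap is available in Kakeya's problem. We also use vanishing contour integrals, and we project out $k$ random directions instead of a fixed one. A shortage of zeros of the $k$-th derivative then forces an integral over the unitary group to vanish. A maximum principle in the complex domain, which takes the place of the gap, shows that it cannot.

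We obtain in this way that Kakeya's radius lies between $n/(\pi p)$ and $12n/p$ for \emph{all} $1\le k<p\le n$. For $p$ proportional to $n$, the bounds of order $n$ and $n^{1/3}$ above are thus replaced by a constant. For the first derivative, we prove the finer statement that $\varphi(n,p)-1$ is of order $(n-p)/p$. The upper bound also extends Totik's theorem to derivatives of every order, with no loss in $k$. The exact value of the radius is not determined here.

Section \ref{sec:model} states the problem. Section \ref{sec:spectral} relates it to a unitary integral and gives the non-vanishing condition. The upper bounds are derived in Section \ref{sec:main}. Section \ref{sec:sharp} contains the lower bounds and a comparison with Marden's bound, and Section \ref{sec:conclusion} concludes.

\textit{Notations:} Zeros are counted with multiplicity and discs are closed. Matrices are in boldface, $(\cdot)^\herm$ is the Hermitian transpose, $\|\cdot\|$ is the spectral norm and $\|\cdot\|_1$ is the trace norm. The matrix $\J_{ij}$ has a one in position $(i,j)$ and zeros elsewhere. The Haar probability measure on the unitary group $\mathrm U(N)$ is written $d\U$. For $K\subset\CC$, we set $K_\varepsilon=\{w:\dist(w,K)\le\varepsilon\}$.

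\section{Problem Model}
\label{sec:model}

Let $1\le k<p\le n$ be integers. Consider a polynomial $P$ of degree $n$ having $p$ zeros $z_1,\ldots,z_p$ in a compact convex set $K$. We call these zeros the \emph{cluster}. Nothing is assumed about the other zeros, which may also lie in $K$ or arbitrarily close to it. We write
\begin{equation}
B(w)=\prod_{i=1}^p(w-z_i),\qquad \Z=\diag(z_1,\ldots,z_p),
\end{equation}
and
\begin{equation}
q=p-k,\qquad m=n-p+1,\qquad x=\frac mp .
\end{equation}

\begin{definition}
The \emph{Kakeya radius} $\varphi_k(n,p)$ is the infimum of the $R$ with the following property: for every $P$ of degree $n$ with at least $p$ zeros in the unit disc, $P^{(k)}$ has at least $p-k$ zeros in $\{|w|\le R\}$.
\end{definition}

Thus $\varphi=\varphi_1$. Our upper bounds are proved by contradiction, starting from the following observation. Suppose that $P^{(k)}$ has at most $q-1$ zeros in $K_\varepsilon$. Since its degree is $n-k=(q-1)+m$, it has $m$ zeros $\xi_1,\ldots,\xi_m$ outside $K_\varepsilon$, and
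\begin{equation}
\label{eq:SE}
P^{(k)}=SE,\quad E(w)=\prod_{j=1}^m(\xi_j-w),\quad \deg S=q-1 .
\end{equation}
Once $B$ and $E$ are fixed, the requirements that $B$ divide $P$ and that $P^{(k)}=SE$ are linear in $(P,S)$. We will show that they have no solution with $S\ne0$ when $\varepsilon$ is large enough.

\section{Spectral Analysis}
\label{sec:spectral}

\subsection{From contour integrals to compressions}

For an invertible $\G\in\CC^{p\times p}$, let $\Y(\G)$ be the upper left $q\times q$ block of $\G^{-1}\Z\G$. For unitary $\G$, this is the compression of $\Z$ to a subspace of codimension $k$. The next result plays the role of the rank-one description of the zeros of the Stieltjes transform in \cite[Lemma~1]{COU11}. The identity in its proof is the Hermite--Genocchi formula when $q=1$. In general, it is a polynomial form of Olshanski's formula for corners of Hermitian matrices \cite{OLS13}.

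\begin{proposition}
\label{prop:contour}
Let $P$ be a polynomial divisible by $B$. Assume that $P^{(k)}=SE$ for polynomials $S$ and $E$, with $S\neq0$ and $\deg S<q$. Then
\begin{equation}
\label{eq:vanish}
\int_{\mathrm U(p)}\det E(\Y(\U))\,d\U=0 .
\end{equation}
\end{proposition}

\begin{IEEEproof}
Let $\mathcal C$ be a positively oriented circle surrounding the cluster. For a polynomial $F$ and $1\le b\le q$, set
\begin{equation}
I_b(F)=\frac1{2\pi\ii}\oint_{\mathcal C}\frac{F(w)w^{b-1}}{B(w)}\,dw .
\end{equation}
This is zero if $B$ divides $F$. It is also zero if $\deg F<k$, since the integrand is then $O(w^{-2})$ at infinity. We claim that, for all polynomials $F_1,\ldots,F_q$,
\begin{equation}
\label{eq:identity}
\det\big[I_b(F_a)\big]_{a,b\le q}
=c\int\frac{\det\big[F_a^{(k)}(y_b)\big]_{a,b\le q}}{\prod_{a<b}(y_a-y_b)}\,d\U ,
\end{equation}
where $c=\prod_{a=1}^q(q-a)!/(p-a)!$ and $y_1,\ldots,y_q$ are the eigenvalues of $\Y(\U)$. The integrand is understood as the symmetric polynomial in the $y_b$ that it defines.

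Both sides are multilinear and alternating in the $F_a$, and both vanish if some $F_a$ has degree less than $k$. It is therefore enough to take $F_a(w)=w^{\ell_a+k}$, where $\ell_a=\lambda_a+q-a$ and $\lambda_1\ge\cdots\ge\lambda_q\ge0$. Near infinity, $1/B(w)=\sum_{r\ge0}h_rw^{-p-r}$, where the $h_r$ are the complete symmetric polynomials of the cluster. Hence $I_b(F_a)=h_{\lambda_a-a+b}$, with $h_r=0$ for $r<0$. By the Jacobi--Trudi formula \cite[Ch.~I]{MAC95}, the left-hand side of \eqref{eq:identity} is the Schur polynomial $s_\lambda(\Z)$. The integrand on the right is
\begin{equation}
s_\lambda(\Y(\U))\prod_{a=1}^q\frac{(\ell_a+k)!}{\ell_a!}.
\end{equation}
Let $\Pj=\diag(\I_q,{\bf 0})$. The matrix $\U^\herm\Z\U\Pj$ has the eigenvalues of $\Y(\U)$ together with $k$ zeros, so $s_\lambda(\Y(\U))=s_\lambda(\U^\herm\Z\U\Pj)$. Schur's lemma, applied to the irreducible polynomial representation with character $s_\lambda$, gives
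\begin{equation}
\int s_\lambda(\U^\herm\Z\U\Pj)\,d\U=s_\lambda(\Z)\frac{s_\lambda(\Pj)}{s_\lambda(\I_p)} .
\end{equation}
By the hook-content formula \cite[Ch.~I]{MAC95},
\begin{equation}
\frac{s_\lambda(\Pj)}{s_\lambda(\I_p)}=\prod_{a=1}^q\prod_{j=1}^{\lambda_a}\frac{q+j-a}{p+j-a}
=\frac1c\prod_{a=1}^q\frac{\ell_a!}{(\ell_a+k)!}.
\end{equation}
This proves \eqref{eq:identity}.

Now choose $F_a$ with $F_a^{(k)}(w)=w^{q-a}E(w)$. The integrand in \eqref{eq:identity} becomes $\prod_bE(y_b)=\det E(\Y(\U))$. If $S(w)=\sum_a\alpha_aw^{q-a}$, then $P-\sum_a\alpha_aF_a$ has degree less than $k$. So $\sum_a\alpha_aI_b(F_a)=I_b(P)=0$ for every $b$, and the determinant on the left vanishes.
\end{IEEEproof}

\subsection{Condition for non-vanishing}

The integrand in \eqref{eq:vanish} is complex, and its phase may vary by an amount of order $pq$. A bound on that phase is therefore of no help. We instead continue the integrand to a complex neighborhood of the unitary group.

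Let $N\ge2$. For an invertible $\G\in\CC^{N\times N}$, let $\kappa(\G)=\|\G\|\|\G^{-1}\|$. For $\rho>1$, define the \emph{tube} $\mathcal T_\rho$ and the number $\tau$ by
\begin{equation}
\mathcal T_\rho=\{\G:\kappa(\G)\le\rho\},\qquad \tau=\frac{\rho-1}{\rho+1}.
\end{equation}
A function $u$ is \emph{scale invariant} if $u(\zeta\G)=u(\G)$ for all $\zeta\in\CC\setminus\{0\}$. The tube is compact modulo scalars. For holomorphic $u$, we define the matrix $\nabla u(\G)$ by
\begin{equation}
\partial_\X u(\G)\triangleq\frac d{dt}u(\G e^{t\X})\Big|_{t=0}=\tr\big(\X\nabla u(\G)\big).
\end{equation}

\begin{assumption}
\label{ass:1}
For some $\rho>1$, the function $V$ is holomorphic and scale invariant on a neighborhood of $\mathcal T_\rho$, and
\begin{equation}
\label{eq:ass}
\|\nabla V(\G)\|<\frac{N\tau}2\qquad\text{for all }\G\in\mathcal T_\rho .
\end{equation}
\end{assumption}

\begin{theorem}
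\label{th:nonzero}
Under Assumption \ref{ass:1},
\begin{equation}
\int_{\mathrm U(N)}e^{V(\U)}\,d\U\neq0 .
\end{equation}
\end{theorem}

The proof is given in Appendices \ref{app:boundary} and \ref{app:nonzero}. The meaning of Assumption \ref{ass:1} is as follows. On holomorphic functions, the Laplacian of $\mathrm U(N)$ acts at the boundary of the tube like a drift toward the interior, of strength $N\tau/2$. Condition \eqref{eq:ass} says that this drift dominates the one created by $V$. The generator of the complex measure $e^Vd\U$ then obeys a maximum principle, as that of a positive measure would.

\section{Counting the Zeros Near a Cluster}
\label{sec:main}

Our main result is the following.

\begin{theorem}
\label{th:main}
Let $K$ be a compact convex set contained in a disc of radius $r>0$. Let $P$ have degree $n$ and at least $p$ zeros in $K$, and set $x=(n-p+1)/p$. Then, for every $1\le k<p$, the derivative $P^{(k)}$ has at least $p-k$ zeros in $K_\varepsilon$, where
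\begin{equation}
\label{eq:eps}
\varepsilon=r\left(6x+4\sqrt{x+2x^2}\right).
\end{equation}
Moreover, for all $1\le k<p\le n$,
\begin{equation}
\label{eq:kakeya}
\frac1\pi\,\frac np\;\le\;\varphi_k(n,p)\;\le\;12\,\frac np .
\end{equation}
\end{theorem}

\begin{remark}
The distance \eqref{eq:eps} does not depend on $k$, and it tends to zero as $p/n\to1$. For $k=1$, this recovers the theorem of \cite{TOT22}. What is new is that the statement holds for all ratios $p/n$ and uniformly over all orders of differentiation.
\end{remark}

The lower bound in \eqref{eq:kakeya} is proved in Section \ref{sec:sharp}. For the rest, we may assume after an affine change of variable that $K$ lies in the unit disc and that $r=1$. Suppose that the conclusion on $K_\varepsilon$ fails. Then \eqref{eq:SE} holds, and Proposition \ref{prop:contour} gives \eqref{eq:vanish}. We first find a tube on which the spectrum of $\Y(\G)$ stays away from the $\xi_j$. We then check Assumption \ref{ass:1} for $V=\log\det E(\Y)$ and $N=p$, so that Theorem \ref{th:nonzero} contradicts \eqref{eq:vanish}.

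\subsection{Determination of the tube}

Let
\begin{equation}
\delta=2\sqrt{\frac x{1+2x}},\qquad\rho=1+\delta .
\end{equation}
A direct computation gives
\begin{equation}
\label{eq:choice}
\delta+\frac{2x\rho}\tau=(1+2x)\delta+6x+\frac{4x}\delta=\varepsilon .
\end{equation}
In particular, $\delta<\varepsilon$.

Take $\G\in\mathcal T_\rho$. By the polar decomposition, $\G$ is a scalar multiple of $\U(\I_p+\Th)$, with $\U$ unitary, $\Th$ Hermitian and $\|\Th\|\le\tau$. Put $\M=\G^{-1}\Z\G$ and $\Z'=\U^\herm\Z\U$. Then
\begin{equation}
\M-\Z'=(\I_p+\Th)^{-1}(\Z'\Th-\Th\Z'),
\end{equation}
so that
\begin{equation}
\|\M-\Z'\|\le\frac{2\tau}{1-\tau}=\delta,\qquad\|\M\|\le\rho .
\end{equation}
The numerical range of $\Z'$ is the convex hull of the cluster, which lies in $K$. The numerical ranges of $\M$ and of its block $\Y=\Y(\G)$ therefore lie in $K_\delta$. For every unit vector ${\bf v}$, we get
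\begin{equation}
\|(\xi_j\I_q-\Y){\bf v}\|\ge|\xi_j-{\bf v}^\herm\Y{\bf v}|\ge\dist(\xi_j,K)-\delta .
\end{equation}
Since $\dist(\xi_j,K)>\varepsilon$, this yields
\begin{equation}
\label{eq:resolvent}
\big\|(\xi_j\I_q-\Y)^{-1}\big\|<\frac1{\varepsilon-\delta}.
\end{equation}

\subsection{Evaluation of the gradient}

The polynomial $E$ has no zero in the open convex set $\{w:\dist(w,K)<\varepsilon\}$, so it has a holomorphic logarithm there. This set contains the spectrum of $\Y(\G)$ for every $\G\in\mathcal T_\rho$. Hence
\begin{equation}
V(\G)=\tr\,(\log E)(\Y(\G))
\end{equation}
is holomorphic and scale invariant near $\mathcal T_\rho$, and $e^V=\det E(\Y)$. Let
\begin{equation}
\Hm=\frac{E'}E(\Y)=-\sum_{j=1}^m(\xi_j\I_q-\Y)^{-1},\quad \widetilde\Hm=\diag(\Hm,{\bf 0}).
\end{equation}
From $\partial_\X\M=\M\X-\X\M$, we obtain $\partial_\X V=\tr(\widetilde\Hm(\M\X-\X\M))$. As $\Hm$ commutes with $\Y$,
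\begin{equation}
\nabla V=\widetilde\Hm\M-\M\widetilde\Hm=\begin{pmatrix}{\bf 0}&\Hm\M_{12}\\-\M_{21}\Hm&{\bf 0}\end{pmatrix},
\end{equation}
where $\M_{12}$ and $\M_{21}$ are the off-diagonal blocks of $\M$. By \eqref{eq:resolvent} and \eqref{eq:choice},
\begin{equation}
\|\nabla V\|\le\rho\|\Hm\|<\frac{\rho m}{\varepsilon-\delta}=\frac{p\tau}2 .
\end{equation}
Assumption \ref{ass:1} thus holds with $N=p$. Theorem \ref{th:nonzero} contradicts \eqref{eq:vanish}, which proves the first statement of Theorem \ref{th:main}.

When $K$ is the unit disc, we use $\sqrt{x+2x^2}\le\sqrt2(x+1/4)$ and $x\le n/p-1/2$ to get
\begin{equation}
\varphi_k(n,p)\le1+\sqrt2+(6+4\sqrt2)x\le12\,\frac np .
\end{equation}
This is the upper bound in \eqref{eq:kakeya}.

\subsection{The first derivative}

In Kakeya's original setting, a single contour integral of the Stieltjes transform of the cluster gives a better bound. It has the right order even when $p$ is close to $n$.

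\begin{theorem}
\label{th:first}
For all $2\le p<n$,
\begin{equation}
\label{eq:first}
\frac1{15}\,\frac{n-p}p\le\varphi_1(n,p)-1\le\frac{2(n-p+1)}p .
\end{equation}
\end{theorem}

\begin{IEEEproof}[Proof of the upper bound]
Suppose that \eqref{eq:SE} holds with $k=1$ and all $|\xi_j|>1+2x$. Then $\sum_j(|\xi_j|-1)^{-1}<p/2$. We may therefore choose $R$ with $1<R<\min_j|\xi_j|$ such that $|wE'(w)/E(w)|<p/2$ on the circle $|w|=R$. On this circle, $\Re[w/(w-z_i)]\ge1/2$ for each $i$. Hence
\begin{equation}
\label{eq:positive}
\Re[g(w)]>0,\qquad g(w)\triangleq w\frac{B'(w)}{B(w)}+w\frac{E'(w)}{E(w)} .
\end{equation}
The function $\psi=P/(BE)$ is holomorphic near $\{|w|\le R\}$ and is not identically zero. Differentiating $P=BE\psi$ gives
\begin{equation}
w\psi'(w)+g(w)\psi(w)=\frac{wS(w)}{B(w)} .
\end{equation}
Multiply by $\overline{\psi(w)}$ and average over the circle. Since $\deg S=p-2$, the Laurent series of $wS/B$ on the circle has only negative powers, so the right-hand side averages to zero. If $\psi=\sum_j\psi_jw^j$, the first term on the left averages to $\sum_jj|\psi_j|^2R^{2j}\ge0$. By \eqref{eq:positive}, the average of the second term has positive real part. This is a contradiction.
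\end{IEEEproof}

\subsection{Discussion}

Theorem \ref{th:nonzero} also gives a Rolle-type theorem for differential operators with constant coefficients.

\begin{corollary}
\label{cor:exp}
Let $N\ge2$.
\begin{enumerate}
\item If $\A,\Cm\in\CC^{N\times N}$ and $\|\A\|\|\Cm\|\le N/24$, then
\begin{equation}
\label{eq:hciz}
\int_{\mathrm U(N)}e^{\tr(\U^\herm\A\U\Cm)}\,d\U\ne0 .
\end{equation}
\item Let $f\not\equiv0$ solve $\prod_{j=1}^N(d/dw-\lambda_j)f=0$, where all $|\lambda_j|\le\Lambda$. If $r\Lambda\le N/24$, then $f$ has at most $N-1$ zeros in any disc of radius $r$.
\end{enumerate}
\end{corollary}

\begin{IEEEproof}
For $V(\G)=\tr(\M\Cm)$ with $\M=\G^{-1}\A\G$, we have $\nabla V=\Cm\M-\M\Cm$. So $\|\nabla V\|\le2\rho\|\A\|\|\Cm\|$ on $\mathcal T_\rho$. With $\rho=1+\sqrt2$, we have $\tau/(4\rho)=(3-2\sqrt2)/4>1/24$, and Assumption \ref{ass:1} holds.

For the second statement, translate the center of the disc to the origin and suppose that $f$ has zeros $z_1,\ldots,z_N$ in it. Take $\A=\diag(z_i)$ and $\Cm=\diag(\lambda_j)$. The Harish-Chandra--Itzykson--Zuber formula \cite{ITZ80} states that the integral in \eqref{eq:hciz} is a nonzero constant times
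\begin{equation}
\frac{\det[e^{z_i\lambda_j}]_{i,j\le N}}{\prod_{i<j}(z_j-z_i)(\lambda_j-\lambda_i)} .
\end{equation}
This quotient is the determinant whose $(i,j)$ entry is the divided difference of $e^{w\lambda}$ at $w=z_1,\ldots,z_i$ and $\lambda=\lambda_1,\ldots,\lambda_j$. In that form, the formula extends by continuity to repeated nodes. The divided differences in $\lambda$ are a basis of the solutions of the differential equation. Expanding $f$ in this basis gives a linear relation between the columns, so the determinant is zero. This contradicts \eqref{eq:hciz}.
\end{IEEEproof}

A zero-free region of this size for \eqref{eq:hciz} with diagonal matrices is the question left by \cite{GGN14}. It is addressed in \cite{NOV20} by combinatorial methods, with an unspecified constant. Corollary \ref{cor:exp} gives an explicit constant and applies to arbitrary matrices. Its second statement may be compared with Tijdeman's bound $3(N-1)+4r\Lambda$ \cite{TIJ71}, which holds for all $r$ but does not give the exact count $N-1$.

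\section{Sharpness}
\label{sec:sharp}

\subsection{Lower bounds}

Two families of polynomials are used. The first is the classical extremal one when $p=2$, and the second is classical for even $p$; see \cite{MAR66}.

\subsubsection{Zeros on a large circle}
Let $\theta=\pi(p-1)/n$. If $\theta\ge\pi/2$, the polynomial $(w-1)^n$ gives $\varphi_k(n,p)\ge1>1/\theta$. Otherwise, let $c=\csc\theta$ and
\begin{equation}
P(w)=(w-c)^n-\big(-e^{-\ii\theta}\cot\theta\big)^n .
\end{equation}
Among its zeros are the $p$ points $c-e^{\ii\omega}\cot\theta$, where $\omega=-\theta+2\pi j/n$ and $0\le j<p$. Since $|\omega|\le\theta$, each has squared modulus at most
\begin{equation}
\csc^2\theta+\cot^2\theta-2\csc\theta\cot\theta\cos\theta=1 .
\end{equation}
All zeros of $P^{(k)}$ are at $c$. Hence $\varphi_k(n,p)\ge\csc\theta>1/\theta$. In both cases $\varphi_k(n,p)\ge n/(\pi p)$, which completes the proof of Theorem \ref{th:main}.

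\subsubsection{Three multiple zeros}
Let $l=n-p\ge1$, $p_1=\lfloor p/2\rfloor$ and $p_2=p-p_1$. Set
\begin{equation}
\sigma^2=\frac{4p_1p_2}{p^2}\,\frac ln\ge\frac89\,\frac{n-p}n,\qquad\sigma>0 .
\end{equation}
For $0<\theta\le\pi/2$, put $\gamma=2\sin\theta/p$ and $w_0=(p_2e^{\ii\theta}+p_1e^{-\ii\theta})/p$, and consider
\begin{equation}
P(w)=(w-e^{\ii\theta})^{p_1}(w-e^{-\ii\theta})^{p_2}(w-w_0-\beta)^l .
\end{equation}
The derivative has $p-2$ zeros at $e^{\pm\ii\theta}$ and $l-1$ zeros at $w_0+\beta$. Its two other zeros are $w_0+v$, where
\begin{equation}
nv^2-\big(p\beta-\ii\gamma l(p_2-p_1)\big)v+l\gamma^2p_1p_2=0 .
\end{equation}
Choose $\beta$ so that $p\beta=2n\sigma\sin\theta+\ii\gamma l(p_2-p_1)$. Then $v=\sigma\sin\theta$ is a double root and $\Re[\beta]\ge v$. All zeros of $P'$, except the $p-2$ at $e^{\pm\ii\theta}$, thus have real part at least $\cos\theta+\sigma\sin\theta$.

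Taking $\tan\theta=\sigma$ gives
\begin{equation}
\varphi_1(n,p)\ge\sqrt{1+\sigma^2}\ge1+\frac{n-p}{3n}.
\end{equation}
This is at least the lower bound in \eqref{eq:first} when $n\le5p$. When $n>5p$, the first family gives $\varphi_1-1\ge(1/\pi-1/5)n/p>n/(15p)$. The proof of Theorem \ref{th:first} is complete.

Taking instead $\theta=\pi/2$ and $K$ the segment $[-\ii,\ii]$, the distance needed is at least $\sigma$. For $p<n\le5p$, we have $\sigma\ge\sqrt x/4$. Hence neither the term $\sqrt x$ nor the term $x$ in \eqref{eq:eps} can be lowered in order. By Theorem \ref{th:first}, the square root is not needed for the first derivative when $K$ is a disc.

\subsection{Comparison}

Table \ref{tab:bounds} evaluates the bounds for $n=1000$. The lower bound shown is the better of the two families above. The bound of Theorem \ref{th:main} is $1+\varepsilon$ with $r=1$. It is the only upper bound in the table that holds for every $k<p$.

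\begin{table}[t]
\caption{Bounds on $\varphi_1(1000,p)$}
\label{tab:bounds}
\centering
\begin{tabular}{c|cccc}
$p$ & Lower bound & Theorem \ref{th:first} & Theorem \ref{th:main} & Marden \cite{MAR39}\\
\hline
$10$ & $35.3$ & $199.2$ & $1158$ & $631$\\
$100$ & $3.26$ & $19.02$ & $107.5$ & $574$\\
$500$ & $1.22$ & $3.01$ & $13.96$ & $319$\\
$900$ & $1.04$ & $1.23$ & $3.16$ & $65$
\end{tabular}
\end{table}

\section{Conclusion}
\label{sec:conclusion}

Kakeya's radius was shown to be of order $n/p$ for all degrees, all cluster sizes and all orders of differentiation. The same argument gave a Gauss--Lucas theorem for clusters in convex sets, with a distance that does not depend on the order of the derivative. Contour integrals around the cluster reduced the count of zeros to the non-vanishing of one unitary integral, which a maximum principle then established. The exact value of $\varphi_k(n,p)$, and the best constants in \eqref{eq:kakeya}, remain open.

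\appendices

\section{The Laplacian at a boundary maximum}
\label{app:boundary}

Let $(\X_\alpha)$ be a basis of the skew-Hermitian $N\times N$ matrices, orthonormal for $\tr(\X^\herm\X')$. Write $\partial_\alpha=\partial_{\X_\alpha}$ and $\mathcal D=\sum_\alpha\partial_\alpha^2$. We will use the identity
\begin{equation}
\label{eq:casimir}
\sum_\alpha\X_\alpha\otimes\X_\alpha=-\sum_{i,j}\J_{ij}\otimes\J_{ji}.
\end{equation}
For $\rho'>\rho$, let $\Omega=\{\G:\kappa(\G)<\rho'\}$. This set is connected, since deforming the singular values joins any of its points to $\mathrm U(N)$.

The next lemma is in the spirit of Jack's lemma for the disc \cite{JAC71}. Maximum principles in the complex domain were used for other oscillatory integrals by Sj\"ostrand and Wang \cite{SJO99}.

\begin{lemma}
\label{le:boundary}
Let $u$ be holomorphic, scale invariant and nonconstant on $\Omega$. If $\Re[u]$ attains its maximum over $\mathcal T_\rho$ at $\G$, then $\nabla u(\G)\ne{\bf 0}$ and
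\begin{equation}
\label{eq:boundary}
\Re[\mathcal Du(\G)]\le-\frac{N\tau}2\,\|\nabla u(\G)\|_1 .
\end{equation}
\end{lemma}

\begin{IEEEproof}
Replacing $u$ by $\G\mapsto u(\U\G\W)$, with $\U$ and $\W$ unitary, preserves the tube, commutes with $\mathcal D$, and conjugates the gradient by a unitary matrix. We may therefore assume that $\G=\Sg=\diag(s_1,\ldots,s_N)$ with $\min_is_i=1$. As $u$ is nonconstant, $\Re[u]$ has no local maximum in $\Omega$. Hence $\max_is_i=\rho$.

The function $\zeta\mapsto\Re[u(\Sg^\zeta)]$ is harmonic near the strip $|\Re[\zeta]|\le1$, and its maximum over the strip is attained at $\zeta=1$. It is not constant, since otherwise $\Re[u]$ would have a local maximum at $\I_N$. By Hopf's lemma, its normal derivative at $\zeta=1$ is nonzero. So $\nabla u(\Sg)\ne{\bf 0}$.

{\it First order conditions.} For skew-Hermitian $\X$ and real $t$, both $\Sg e^{t\X}$ and $e^{t\X}\Sg$ lie in $\mathcal T_\rho$. It follows that $\nabla u(\Sg)$ and $\Sg\nabla u(\Sg)\Sg^{-1}$ are Hermitian. Thus $\nabla u(\Sg)$ commutes with $\Sg^2$, and hence with $\Sg$. After a unitary conjugation that fixes $\Sg$, we have
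\begin{equation}
\nabla u(\Sg)=\diag(d_1,\ldots,d_N),
\end{equation}
with real $d_i$. Scale invariance gives $\sum_id_i=0$. If $s_i<\rho$, a small increase of $s_i$ stays in the tube, so $d_i\le0$. If $s_i>1$, a small decrease stays in the tube, so $d_i\ge0$. Therefore $d_i>0$ only where $s_i=\rho$, and $d_i<0$ only where $s_i=1$. The positive $d_i$ sum to $D=\|\nabla u(\Sg)\|_1/2$, and the negative ones sum to $-D$.

{\it Second order conditions.} Let $L$ and $Q$ be the complex differential and the complex Hessian of $u$ at $\Sg$, with $u$ viewed as a function of the matrix entries. Then $L(\J_{ii})=d_i/s_i$ and $L(\Sg)=0$. Put $Q_{ij}=Q(\J_{ij},\J_{ji})$. We have $\partial_\X^2u(\Sg)=Q(\Sg\X,\Sg\X)+L(\Sg\X^2)$, so \eqref{eq:casimir} gives
\begin{equation}
\label{eq:Du}
\mathcal Du(\Sg)=-\sum_{i,j}s_is_jQ_{ij}.
\end{equation}
Every smooth curve ${\bm\Gamma}(t)$ in $\mathcal T_\rho$ with ${\bm\Gamma}(0)=\Sg$ satisfies, at $t=0$,
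\begin{equation}
\label{eq:second}
\Re\big[Q({\bm\Gamma}',{\bm\Gamma}')+L({\bm\Gamma}'')\big]\le0 .
\end{equation}
For $i\ne j$ and $a\in\{1,\ii\}$, take $\X=a\J_{ij}-\bar a\J_{ji}$ and ${\bm\Gamma}(t)=e^{t\X}\Sg e^{t\X}$. Then
\begin{equation}
{\bm\Gamma}'=(s_i+s_j)\X,\quad{\bm\Gamma}''=-2(s_i+s_j)(\J_{ii}+\J_{jj}).
\end{equation}
The average of $Q(\X,\X)$ over the two values of $a$ is $-2Q_{ij}$. Averaging \eqref{eq:second} therefore yields
\begin{equation}
\label{eq:pair}
-s_is_j\Re[Q_{ij}]\le\frac{s_jd_i+s_id_j}{s_i+s_j}.
\end{equation}
The curve ${\bm\Gamma}(t)=\Sg e^{\ii t\J_{ii}}$ gives $-s_i^2\Re[Q_{ii}]\le d_i$, which is \eqref{eq:pair} for $i=j$. Summing \eqref{eq:pair} over all $(i,j)$ in \eqref{eq:Du}, we find
\begin{align}
\Re[\mathcal Du(\Sg)]&\le\sum_id_i\sum_j\frac{2s_j}{s_i+s_j}\nonumber\\
&=-D\sum_j\left(\frac{2s_j}{1+s_j}-\frac{2s_j}{\rho+s_j}\right)\nonumber\\
&=-D\sum_j\frac{2(\rho-1)}{1+\rho+s_j+\rho/s_j}.
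\end{align}
On $[1,\rho]$, we have $s+\rho/s\le1+\rho$. Each term of the last sum is thus at least $\tau$, and \eqref{eq:boundary} follows.
\end{IEEEproof}

\section{Proof of Theorem \ref{th:nonzero}}
\label{app:nonzero}

By compactness, we can choose $\rho'>\rho$ such that $V$ is holomorphic on a neighborhood of the closure of $\Omega$ in the group of invertible matrices. Then $e^{-V}$ and the $\partial_\alpha V$ are bounded on $\Omega$. Define
\begin{equation}
\mathcal Lu=\mathcal Du+\sum_\alpha\partial_\alpha V\,\partial_\alpha u=\mathcal Du-\tr(\nabla V\nabla u),
\end{equation}
where the second equality comes from \eqref{eq:casimir}. Since $e^V\mathcal Lu=\sum_\alpha\partial_\alpha(e^V\partial_\alpha u)$, the invariance of the Haar measure gives
\begin{equation}
\label{eq:parts}
\int_{\mathrm U(N)}e^V\mathcal Lu\,d\U=0
\end{equation}
for every $u$ holomorphic on $\Omega$. We shall solve the Poisson equation $c+\mathcal Lu=e^{-V}$ for a function $u$ and a constant $c$.

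{\bf 1. Uniqueness.} Suppose that $u$ is holomorphic and scale invariant on $\Omega$, and that $\mathcal Lu$ is constant. We claim that $u$ is constant. After multiplying $u$ by a number of modulus one, we may assume that $\mathcal Lu$ is real and nonnegative. If $u$ were nonconstant, Lemma \ref{le:boundary} and \eqref{eq:ass} would give, at a maximum point of $\Re[u]$ over $\mathcal T_\rho$,
\begin{equation}
\Re[\mathcal Lu]\le\Big(\|\nabla V\|-\frac{N\tau}2\Big)\|\nabla u\|_1<0 .
\end{equation}
This is impossible.

{\bf 2. Inversion of $\mathcal D$.} Let $\mathcal H$ be the Hilbert space of scale invariant holomorphic functions on $\Omega$ that are square integrable for the Haar measure of $\mathrm{PGL}_N(\CC)$. The image of $\Omega$ in this group is relatively compact, so $\mathcal H$ contains the bounded scale invariant holomorphic functions. Convergence in $\mathcal H$ implies locally uniform convergence of all derivatives.

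Right translations define a continuous unitary representation of $\mathrm U(N)$ on $\mathcal H$. By the Peter--Weyl theorem, $\mathcal H$ is the orthogonal sum of its isotypic components $\mathcal H_\nu$. Restriction to $\mathrm U(N)$ commutes with right translations. It is also injective, since a holomorphic function on the connected set $\Omega$ that vanishes on $\mathrm U(N)$ is zero. Hence each $\mathcal H_\nu$ is finite dimensional, and the trivial component consists of the constants.

On $\mathcal H_\nu$, the operator $\mathcal D$ is multiplication by $-c_\nu$, where $c_\nu$ is the Casimir eigenvalue. We have $c_\nu>0$ for nontrivial $\nu$, and only finitely many $c_\nu$ lie below any given bound. Each $\partial_\alpha$ preserves $\mathcal H_\nu$ and is skew-adjoint on it, so that
\begin{equation}
\label{eq:grad}
\sum_\alpha\|\partial_\alpha v\|_{\mathcal H}^2=c_\nu\|v\|_{\mathcal H}^2,\qquad v\in\mathcal H_\nu .
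\end{equation}
Let $\mathcal K$ be zero on the constants and multiplication by $-1/c_\nu$ on every other component. Let $c(v)$ denote the constant component of $v$. Then $\mathcal D\mathcal Kv=v-c(v)$. By \eqref{eq:grad}, $\partial_\alpha\mathcal K$ has norm at most $c_\nu^{-1/2}$ on each nontrivial $\mathcal H_\nu$. It is therefore a compact operator on $\mathcal H$.

{\bf 3. Existence.} Consider the operator on $\mathcal H$ defined by
\begin{equation}
\mathcal Av=c(v)+\mathcal L\mathcal Kv=v+\sum_\alpha\partial_\alpha V\,\partial_\alpha\mathcal Kv .
\end{equation}
It is the identity plus a compact operator. If $\mathcal Av=0$, then $\mathcal L\mathcal Kv$ is constant, and Step 1 shows that $\mathcal Kv$ is constant. The last sum then vanishes, and so $v=0$. By the Fredholm alternative, $\mathcal A$ is onto.

In particular, $e^{-V}=c+\mathcal Lu$ for some $u\in\mathcal H$ and $c\in\CC$. Multiplying by $e^V$, integrating over $\mathrm U(N)$ and using \eqref{eq:parts}, we obtain
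\begin{equation}
1=c\int_{\mathrm U(N)}e^V\,d\U .
\end{equation}
The integral is therefore nonzero. \hfill$\blacksquare$

\end{document}
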